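# The Hodge filtration splits up to the different, and Hodge numbers are finitely determined

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be smooth and proper over the ring of integers of a $p$-adic field $K$, with no restriction on $p$, the dimension or the ramification. We prove that the integral Hodge–de Rham spectral sequence of $X$ degenerates up to torsion of explicitly bounded exponent. The bound depends only on $K$ and the cohomological degree, and it is linear in the valuation of the different. We deduce that the Hodge numbers of the generic fibre are determined by the reduction of $X$ modulo an explicit power of the uniformizer. Linear growth in the different is necessary: for every $N$ we construct smooth projective threefolds that are isomorphic modulo $p^N$ and have different Hodge numbers. We also disprove, for every $p$, Yang's conjecture on abstract Hodge polygons.

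## 1. Introduction

Let $k$ be a perfect field of characteristic $p$ and $W=W(k)$. Let $K/W[1/p]$ be totally ramified of degree $e$, with ring of integers $\mathcal O$ and uniformizer $\pi$. Write $(\pi^D)$ for the different, so that
$$e-1\le D\le e-1+e\,v_p(e).$$
For a smooth proper formal scheme $X/\mathcal O$, let $h^{i,j}(X_K)=\operatorname{rank}H^j(X,\Omega^i)$ be the Hodge numbers of its generic fibre. We study two questions. How much of the Hodge decomposition holds integrally? How much of $X$ is needed to determine $h^{i,j}(X_K)$?

### Previous results

* For $e=1$ and $\dim X<p$, the integral Hodge–de Rham spectral sequence degenerates, by Fontaine–Messing and Kato [FM, Ka]; see also Deligne–Illusie [DI].
* Li [Li2] proved degeneration, with split Hodge filtration, when $e\dim X<p-1$ and $X$ satisfies a lifting hypothesis. He deduced that the special fibre $X_k$ then determines $h^{i,j}(X_K)$. Li–Liu [LL2] refined this.
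* Outside these ranges the conclusions fail. Petrov [Pe] found $X/W$ of dimension $p+1$ whose special fibre has a nondegenerate spectral sequence. Li [Li1] found two ramified lifts of one threefold with different Hodge numbers.
* Yang [Ya] proved in general that the Hodge polygon of $X_K$ lies on or above the Hodge–Witt polygon of $X_k$. He conjectured that it lies on or below the abstract Hodge polygon of $X_k$, and proved this under torsion-freeness hypotheses.

There are also related uniform results. Gabber–Li [GL] bound the exponent of crystalline torsion in terms of that of étale torsion. Sen operators control the conjugate filtration [BL, Ph]. Hahn–Levy–Senger [HLS] recover étale cohomology modulo $p^c$ from a finite-level reduction, with a level that grows with $c$. We know of no earlier bound on the Hodge–de Rham differentials, or on the level determining the Hodge numbers, that holds for all $X$ and is independent of $X$.

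### New results

Put
$$\kappa(n)=nD+2\left\lfloor \frac{ne}{p-1}\right\rfloor .$$

**Theorem A (uniform degeneration).** *Let $X/\mathcal O$ be a smooth proper formal scheme of relative dimension $d$, and let $a\ge0$.*

1. *For every $n\ge 0$, the connecting map $H^n(X,\Omega^{<a})\to H^{n+1}(X,\Omega^{\ge a})$ is killed by $\pi^{\kappa(n)+n}$. So is every differential leaving total degree $n$ in the integral Hodge–de Rham spectral sequence.*
2. *The morphism $R\Gamma(X,\Omega^{<a})\to R\Gamma(X,\Omega^{\ge a})[1]$ in the derived category of $\mathcal O$-modules is killed by $\pi^{\kappa(d)+d}$.*

The element in (1) has $p$-adic valuation at most $n\left(1+v_p(e)+\frac2{p-1}\right)$. In particular, one bound serves all tamely ramified fields.

**Theorem B (finite determinacy).** *Let $X,X'$ be smooth proper formal schemes over $\mathcal O$ of pure relative dimension $d\ge1$, and let $n\ge1$.*

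1. *If $X$ and $X'$ are isomorphic over $\mathcal O/\pi^{\kappa(n)+2}$, then $h^{i,j}(X_K)=h^{i,j}(X'_K)$ whenever $i+j\le n$.*
2. *If they are isomorphic over $\mathcal O/\pi^{\kappa(2d)+2}$, then $H^j(X,\Omega^i)\cong H^j(X',\Omega^i)$ as $\mathcal O$-modules for all $i,j$.*

For example, over $W$ the Hodge numbers in degree $n$ are determined by $X$ modulo $p^{2+2\lfloor n/(p-1)\rfloor}$. This is not a formal consequence of base change. Hodge cohomology can have torsion of arbitrarily large exponent, and reduction modulo a fixed power of $\pi$ confuses such torsion with free summands.

**Theorem C (the different is necessary).** *For every prime $p$ and every $N\ge1$, there are a finite unramified extension $K$ of $\mathbb Q_p(\zeta_{p^{3N}})$ and smooth projective threefolds $X,X'$ over $\mathcal O$ such that*
$$X\otimes\mathcal O/p^N\cong X'\otimes\mathcal O/p^N,\qquad h^{2,0}(X'_K)-h^{2,0}(X_K)=2p^{2N}.$$
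*For at least one of them, some connecting map in Theorem A(1) with $n\le2$ is not killed by $p^N/\pi$.*

For these fields $D/e=3N-\frac1{p-1}$, so Theorem B shows that $h^{2,0}$ is determined modulo $p^{6N+3}$. Thus, in degree two, Theorems A and B have the correct order of growth along the cyclotomic tower. Over $\mathcal O_{\mathbb C_p}$, which is the setting of [Ya], no fixed finite level determines the Hodge numbers of threefolds.

The *abstract Hodge polygon* of $X_k$ in degree $n$ has as slopes the valuations of the elementary divisors of Frobenius on $H^n_{\rm cris}(X_k/W)/\text{torsion}$.

**Theorem D.** *For every prime $p$ there are a finite extension $K/\mathbb Q_p$ and a smooth projective threefold $X/\mathcal O$, with geometrically connected fibres, such that $h^{2,0}(X_K)=h^{0,2}(X_K)=0$ and Frobenius on $H^2_{\rm cris}(X_k/W)/\text{torsion}$ is not divisible by $p$.*

Here the degree-two Hodge polygon of $X_K$ is the line of slope $1$, while the abstract Hodge polygon starts with slope $0$. So the conjecture of [Ya, §3.2] is false.

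We do not claim that the constants in Theorems A and B are optimal. In the classical range, the results quoted above are sharper. Li's question [Li1], whether $X_k$ alone determines the Hodge numbers when $e=1$, remains open.

**Method.** We restrict Breuil–Kisin cohomology to a small disc around $\pi$. There it agrees, up to an error governed by the different, with the Rees module of the Hodge filtration. Hodge–de Rham differentials therefore produce torsion supported at the centre of the disc. We bound this torsion by iterating Frobenius $r$ times and letting $r\to\infty$, a device suggested by [Ya].

## 2. Cohomological input

Tensor products of complexes are derived. In §§2–4, $X/\mathcal O$ is smooth and proper of relative dimension $d$.

Let $F^\bullet$ be a decreasingly filtered complex with $F^i=F^0$ for $i\le0$. Its Rees complex is the graded $\mathbb Z[t]$-complex
$$\operatorname{Rees}(F)=\bigoplus_{i\in\mathbb Z}F^it^{-i}.$$
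This construction takes filtered tensor products to tensor products. The Rees complex of the Hodge filtration is
$$\mathcal H=R\Gamma\big(X,(\Omega^\bullet[t],\,t\,\mathrm d)\big).$$
It is perfect over $\mathcal O[t]$.

### Derived de Rham cohomology

Write $\mathrm{dR}_{Y/A}$ for derived de Rham cohomology with its Hodge filtration. It is not Hodge-completed. In statements involving $\mathrm{dR}$, all complexes and tensor products are derived $p$-completed. We use three standard facts [Bh].

* $\mathrm{dR}_{X/\mathcal O}=R\Gamma(X,\Omega^\bullet)$, with its usual filtration.
* $\mathrm{dR}_{\mathbb Z/\mathbb Z[x]}$ is the divided power algebra $\mathbb Z\langle x\rangle$, with its divided power filtration.
* The functor $(A\to A')\mapsto \mathrm{dR}_{A'/A}$ takes derived pushouts of arrows to filtered tensor products. Indeed, it is left Kan extended from polynomial arrows, on which it preserves finite coproducts.

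The last fact applies to our schemes by using a finite affine cover.

**Lemma 2.1.** *Let $A$ be an $\mathcal O$-algebra, $f\in A$ a nonzerodivisor, and $Y=X\otimes_{\mathcal O}A/f$. Put $\mathcal D=\operatorname{Rees}(\mathrm{dR}_{(A/f)/A})$. Let $S$ be a $p$-complete, $p$-torsion-free $A$-algebra in which $f=t_0w_0$, with $w_0^j/j!\in S$ for all $j$. These data define an $A$-algebra map $\mathcal D\to S$ with $t\mapsto t_0$, and*
$$\operatorname{Rees}(\mathrm{dR}_{Y/A})\otimes_{\mathcal D}S\simeq\mathcal H\otimes_{\mathcal O[t],\,t\mapsto t_0}S .$$

*Proof.* We have $\operatorname{Rees}(\mathbb Z\langle x\rangle)=\mathbb Z[t]\langle w\rangle$ with $x=tw$. Base change along $x\mapsto f$ gives
$$\mathcal D=A[t]\langle w\rangle/(tw-f).$$
Send $t$ to $t_0$ and $w^{[j]}$ to $w_0^j/j!$.

The arrow $A\to\mathcal O_Y$ is the pushout of $\mathcal O\to\mathcal O_X$ and $A\to A/f$ over $\mathcal O\to\mathcal O$. Hence $\operatorname{Rees}(\mathrm{dR}_{Y/A})\simeq\mathcal H\otimes_{\mathcal O[t]}\mathcal D$, and the assertion follows. ∎

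### Prismatic cohomology

Let $\mathfrak S=W[[z]]$, with Frobenius $\varphi$ extending the Witt Frobenius $\sigma$ by $z\mapsto z^p$. Let $E(z)$ be the Eisenstein polynomial of $\pi$, so that $\delta=E'(\pi)$ generates the different. Let $\boldsymbol\Delta$ be the prismatic complex of $X$ over $(\mathfrak S,(E))$. Put $\overline{\boldsymbol\Delta}=\boldsymbol\Delta/E$ and $P=R\Gamma(X,\boldsymbol\Delta)$. We trivialize Breuil–Kisin twists using $E$. We use the following results.

**(P1)** The complex $P$ is perfect, and the cohomology sheaves of $\overline{\boldsymbol\Delta}$ are the $\Omega^i_X$. Each $H^i(P)[1/p]$ is free over $\mathfrak S[1/p]$. See [BS, Theorem 1.8] and [BMS, Proposition 4.3].

**(P2)** The complex $\varphi^*P$ carries the Nygaard filtration $\mathrm{Nyg}^\bullet$. Frobenius is a map $\mathrm{Nyg}^\bullet\to E^\bullet P$ of filtered $(\mathfrak S,E^\bullet)$-complexes. On $\mathrm{gr}^b$ it is the natural map
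$$R\Gamma(X,\tau_{\le b}\overline{\boldsymbol\Delta})\to R\Gamma(X,\overline{\boldsymbol\Delta}).$$
The map $\mathrm{Nyg}^b\to E^bP$ is an isomorphism for $b\ge d$. See [BS, Theorems 15.2 and 15.3] and [LL1, Lemma 7.8].

**(P3)** (Li–Liu [LL1, §§1, 4].) There is a filtered $\mathrm{dR}_{\mathcal O/\mathfrak S}$-linear isomorphism
$$\mathrm{Nyg}^\bullet\otimes_{(\mathfrak S,E^\bullet)}\mathrm{dR}_{\mathcal O/\mathfrak S}\simeq \mathrm{dR}_{X/\mathfrak S}.$$

Put
$$R=\operatorname{Rees}(\mathfrak S,E^\bullet)=\mathfrak S[u,t]/(ut-E),\qquad \mathcal N=\operatorname{Rees}(\mathrm{Nyg}^\bullet).$$
Frobenius gives a map $\mathcal N\to P\otimes_{\mathfrak S}R$ of graded $R$-complexes.

## 3. Proof of Theorem A

### The cone of Frobenius

**Lemma 3.1.** *The complex $\mathcal N$ is perfect over $R$. For every $R$-module $M$, the kernel of*
$$H^{n+1}(\mathcal N\otimes_RM)\to H^{n+1}(P\otimes_{\mathfrak S}M)$$
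*is killed by $u^d$. If $n\ge0$ and $u$ acts injectively on $M$, it is also killed by $u^n$.*

*Proof.* Represent the cone $\mathcal Q$ of $\mathcal N\to P\otimes R$ by a complex of free graded $R$-modules. It is then the Rees complex of a filtration $Q^\bullet$ by subcomplexes, with $EQ^i\subset Q^{i+1}$. The inclusion $Q^0\subset Q^i$ is a quasi-isomorphism for $i\le0$. By (P2), $Q^i$ is acyclic for $i\ge d$, and for $b\ge0$
$$C_b:=Q^b/Q^{b+1}\simeq R\Gamma(X,\tau_{>b}\overline{\boldsymbol\Delta}).$$
By (P1), $C_b$ is an iterated extension of the complexes $R\Gamma(X,\Omega^j)[-j]$ with $j>b$. So it is represented by a bounded complex of finite free $\mathcal O$-modules in degrees $\ge b+1$.

Put $\mathcal Q_b=\bigoplus_iQ^{\max(i,b)}t^{-i}$. Then $\mathcal Q_0\simeq\mathcal Q$, $\mathcal Q_d\simeq0$, and $u\mathcal Q_b\subset\mathcal Q_{b+1}$. Since $R/u=\mathcal O[t]$,
$$\mathcal Q_b/\mathcal Q_{b+1}=\bigoplus_{i\le b}C_bt^{-i}\cong C_b\otimes_{\mathcal O}R/u .$$
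Thus $\mathcal Q$ is perfect, and so is $\mathcal N$.

The complex $\mathcal Q\otimes_RM$ is an iterated extension of the complexes
$$C_b\otimes_{\mathcal O}(R/u\otimes^L_RM),\qquad 0\le b<d.$$
Their cohomology is killed by $u$. If $u$ is injective on $M$, the $b$-th complex lies in degrees $\ge b+1$, so only those with $b<n$ contribute to $H^n$. The kernel in question is a quotient of $H^n(\mathcal Q\otimes_RM)$, which gives both bounds. ∎

Any $\mathfrak S$-module $M$ is an $R$-module through $t=1$, $u=E$. In that case the lemma bounds the kernel of Frobenius $H^{n+1}(\varphi^*P\otimes M)\to H^{n+1}(P\otimes M)$ by a power of $E$.

### A disc around $\pi$

Put $\mathcal O'=\mathcal O[\pi^{1/(p-1)}]$ and $\lambda=\pi^{e/(p-1)}$. Since $v_p(j!)\le\frac{j-1}{p-1}$, we have $\lambda^{j-1}/j!\in\mathcal O'$ for all $j\ge1$. Make $B=\mathcal O'[[s]]$ an $\mathfrak S$-algebra by
$$z\longmapsto\pi(1+\lambda s).$$
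In $B$, the element $z$ is a unit multiple of $\pi$.

**Lemma 3.2.** *The image of $E$ in $B$ is a unit multiple of $\pi\lambda\delta s$.*

*Proof.* Write $E=\sum a_iz^i$. The nonzero terms of $\delta=\sum_{i=1}^e ia_i\pi^{i-1}$ have $\pi$-adic valuations that are distinct modulo $e$. Hence $\delta$ divides each term. As $E(\pi)=0$,
$$E(\pi(1+\lambda s))=\pi\lambda s\sum_{i\ge1}ia_i\pi^{i-1}\sum_{j\ge1}\binom{i-1}{j-1}\frac{\lambda^{j-1}}{j}s^{j-1}.$$
The double sum lies in $\delta B$ and has constant term $\delta$. ∎

We will use the following observation twice. Let $A'=A[y]/(y^h-\alpha)$, and let $x$ be an element of an $A$-module $H$. Since $1,y,\dots,y^{h-1}$ is a basis of $A'$,
$$x\otimes y^\rho=0\text{ in }H\otimes_AA'\quad\Longrightarrow\quad \alpha^{\lfloor\rho/h\rfloor}x=0. \tag{3.1}$$

For the rest of this section, $M$ is a finitely generated $\mathcal O$-module and $M_B=M\otimes_{\mathcal O}B$. We let $m=d$. If $M$ is free and $n\ge0$, we may instead take $m=n$.

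The next lemma is in the spirit of the torsion bounds of Min [Min] and Gabber–Li [GL].

**Lemma 3.3.** *The $s$-power torsion in $H^{n+1}(P\otimes_{\mathfrak S}M_B)$ is killed by $\pi^{\lfloor me/(p-1)\rfloor}$.*

*Proof.* The ring $\mathfrak S[1/z]$ is a principal ideal domain in which $p$ is prime. By (P1), the torsion in $H^*(P)[1/z]$ is $p$-power torsion. Hence $P[1/z]\simeq T\otimes_W\mathfrak S[1/z]$, where $T$ is a finite sum of shifts of modules $W$ and $W/p^i$. Since both complexes are perfect, there are $\nu\ge0$ and maps
$$P\to T\otimes_W\mathfrak S\to P\quad\text{with composite }z^\nu. \tag{3.2}$$

Fix $r\ge1$ and put $B_r=B[y]/(y^{p^r}-z)$. This is a complete local ring. For $0\le j\le r$, let $\iota_j:\mathfrak S\to B_r$ be $\sigma^{-j}$ on $W$ and send $z$ to $y^{p^{r-j}}$. Then $\iota_j\circ\varphi=\iota_{j-1}$. Put
$$H_j=H^{n+1}\big(P\otimes_{\mathfrak S,\iota_j}(M\otimes_{\mathcal O}B_r)\big).$$
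Frobenius gives $B_r$-linear maps $H_0\to H_1\to\dots\to H_r$.

In $B_r$, the element $p$ is a unit multiple of $y^{ep^r}$. Since $E\equiv z^e \pmod p$, the element $\iota_j(E)$ is a unit multiple of the nonzerodivisor $y^{ep^{r-j}}$ for $j\ge1$. By Lemma 3.1, the kernel of $H_{j-1}\to H_j$ is killed by $y^{mep^{r-j}}$.

The cohomology of $T\otimes_W(M\otimes B_r)$ is a sum of modules $M'\otimes_{\mathcal O}B_r$ with $M'$ finitely generated over $\mathcal O$. These have no $s$-torsion, because $B_r$ is finite free over $\mathcal O[[s]]$. By (3.2), the $s$-power torsion in $H_r$ is therefore killed by $\iota_r(z^\nu)=y^\nu$.

Consequently the $s$-power torsion in $H_0=H^{n+1}(P\otimes M_B)\otimes_BB_r$ is killed by $y^\rho$, where
$$\rho=me(p^{r-1}+\dots+1)+\nu.$$
By (3.1), the $s$-power torsion in $H^{n+1}(P\otimes M_B)$ is killed by $z^{\lfloor\rho/p^r\rfloor}$. Now $\rho/p^r\to me/(p-1)$ as $r\to\infty$. So $\lfloor\rho/p^r\rfloor\le\lfloor me/(p-1)\rfloor$ for large $r$. ∎

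### Comparison with the Hodge filtration

Let $c\in\{1,\pi\}$. Make $B$ an $R$-algebra and an $\mathcal O[t]$-algebra by $t\mapsto cs$ and $u\mapsto E/(cs)$. By Lemma 3.2,
$$u=(\pi/c)\,\delta\lambda\cdot(\text{unit})\quad\text{in }B. \tag{3.3}$$

**Lemma 3.4.** *There is an isomorphism $\mathcal N\otimes_RB\simeq\mathcal H\otimes_{\mathcal O[t]}B$.*

*Proof.* Take $A=\mathcal O[[z]]$ and $f=z-\pi$, so that $A/f=\mathcal O$. The arrow $A\to\mathcal O_X$ is the pushout of $\mathfrak S\to\mathcal O_X$ and $A\to\mathcal O$ over $\mathfrak S\to\mathcal O$. Hence
$$\mathrm{dR}_{X/A}\simeq\mathrm{dR}_{X/\mathfrak S}\otimes_{\mathrm{dR}_{\mathcal O/\mathfrak S}}\mathrm{dR}_{\mathcal O/A}.$$
By (P3), $\operatorname{Rees}(\mathrm{dR}_{X/A})\simeq\mathcal N\otimes_R\mathcal D$, with $\mathcal D$ as in Lemma 2.1.

Apply that lemma with $S=B$, $t_0=cs$ and $w_0=\pi\lambda/c$. The composite $R\to\mathcal D\to B$ is $\mathfrak S$-linear and sends $t$ to $cs$. Since $B$ is a domain, it is the map chosen above. This proves the assertion after $p$-completion. Both sides are perfect over $B$, so they are already complete. ∎

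Put
$$F^a_c=R\Gamma\big(X,(\Omega^{\ge a},\,c\,\mathrm d)\big).$$
For $c=1$ this is the Hodge filtration. The case $c=\pi$ gives the better exponent needed for Theorem B.

**Theorem 3.5.** *The kernel of $H^{n+1}(F^a_c\otimes M)\to H^{n+1}(F^0_c\otimes M)$ is killed by $(\pi/c)^m\pi^{\kappa(m)}$.*

*Proof.* The complex $\mathcal H\otimes_{\mathcal O[t],\,t\mapsto cs}\mathcal O[s]$ is the Rees complex of $F_c^\bullet$ in the variable $s$. So the kernel embeds in the $s$-power torsion submodule $\mathcal T$ of
$$\bigoplus_iH^{n+1}(F_c^i\otimes M)s^{-i}.$$
The ring $B$ is flat over $\mathcal O[s]$. By Lemma 3.4, the module $\mathcal T\otimes_{\mathcal O[s]}B=\mathcal T\otimes_{\mathcal O}\mathcal O'$ embeds in $H^{n+1}(\mathcal N\otimes_RM_B)$.

By Lemmas 3.1 and 3.3, this module is killed by $u^m\pi^{\lfloor me/(p-1)\rfloor}$. Substitute (3.3), and apply (3.1) to $\mathcal O'/\mathcal O$ and $\lambda^m=(\pi^{1/(p-1)})^{me}$. We find that $\mathcal T$ is killed by
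$$(\pi/c)^m\delta^m\pi^{2\lfloor me/(p-1)\rfloor}.\qquad∎$$

*Proof of Theorem A.* (1) Take $c=1$, $M=\mathcal O$ and $m=n$. The image of the connecting map is the kernel bounded in Theorem 3.5. Every value of a differential leaving degree $n$ is represented by an element of such a kernel.

(2) Let $G=R\Gamma(X,\Omega^{<a})[-1]$. Let $\theta:G\to F_1^a$ be $\pi^{\kappa(d)+d}$ times the connecting morphism. By Theorem 3.5, $\theta\otimes M$ is zero on cohomology for every finitely generated $M$. The dual $G^\vee$ is a finite sum of shifts of such modules. So $\theta\otimes G^\vee$ induces the zero map $\operatorname{Hom}(G,G)\to\operatorname{Hom}(G,F^a_1)$. This map sends the identity to $\theta$. ∎

## 4. Proof of Theorem B

The following argument is modelled on Maranda's theorem for lattices over orders.

**Proposition 4.1.** *Let $c\in\{1,\pi\}$, and let $0\ne q\in\pi\mathcal O$ satisfy $q^j/j!\in q\mathcal O$ for all $j\ge1$. Suppose that $X$ and $X'$ have the same reduction $Y$ modulo $cq$. Suppose that, for both of them, $q/\pi$ kills the kernel of $H^{j+1}(F_c^a)\to H^{j+1}(F_c^0)$ for all $a$ and all $j\le n$.*

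*Then for $j\le n$ the subspace*
$$V^j_a=\operatorname{im}\big(H^j(F_c^a)\to H^j(F_c^a/\pi)\big)$$
*is the same for $X$ and $X'$. Moreover, $X_K$ and $X'_K$ have the same Hodge numbers in degrees $\le n$.*

*Proof.* We drop the subscript $c$.

*Step 1: the diagram $F^0\to F^0/q\leftarrow F^a/q$ depends only on $Y$.* This is clear for the right-hand arrow. For the left-hand arrow, apply Lemma 2.1 with $A=S=\mathcal O$, $f=cq$, $t_0=c$ and $w_0=q$. It gives
$$F^0\simeq\operatorname{Rees}(\mathrm{dR}_{Y/\mathcal O})\otimes_{\mathcal D}\mathcal O.$$
The map $\mathcal D\to\mathcal O/q$ kills $w^{[j]}$ for all $j\ge1$, so it factors through $(\mathcal O/f)[t]$. By functoriality of the isomorphism in Lemma 2.1, reduction modulo $q$ is the natural map from the complex above to
$$\operatorname{Rees}(\mathrm{dR}_{Y/(\mathcal O/f)})\otimes_{(\mathcal O/f)[t]}\mathcal O/q=R\Gamma\big(Y\otimes\mathcal O/q,(\Omega^\bullet,c\,\mathrm d)\big).$$
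This description involves only $Y$.

*Step 2: the diagram determines $V_a^j$.* Let $U\subset H^j(F^a/q)$ consist of the classes whose image in $H^j(F^0/q)$ lifts to $H^j(F^0)$. We claim that $V^j_a$ is the image of $U$ in $H^j(F^a/\pi)$. It is clearly contained in that image.

Conversely, let $x\in U$. Its Bockstein $b_q(x)\in H^{j+1}(F^a)$ dies in $H^{j+1}(F^0)$, so it is killed by $q/\pi$. The reduction $\bar x\in H^j(F^a/\pi)$ has Bockstein
$$b_\pi(\bar x)=(q/\pi)\,b_q(x)=0.$$
Hence $\bar x\in V^j_a$.

*Step 3: the Hodge numbers.* Let $r_j$ be the rank of $H^j(F^a)$, and let $g_j$ be the minimal number of generators of its torsion submodule. Then
$$\dim V_a^j=r_j+g_j,\qquad \dim H^{j-1}(F^a/\pi)=r_{j-1}+g_{j-1}+g_j .$$
By Theorem 3.5, the spectral sequence of $F^\bullet$ degenerates after inverting $p$. Therefore
$$\sum_{i\ge a}h^{i,j-i}(X_K)=r_j=\dim V_a^j+\dim V_a^{j-1}-\dim H^{j-1}(F^a/\pi).$$
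For $j\le n$, the right side is the same for $X$ and $X'$. ∎

*Proof of Theorem B.* (1) Take $c=\pi$ and $q=\pi^{\kappa(n)+1}$. Since $\kappa(n)+1\ge e/(p-1)$, the divided power condition holds. Theorem 3.5 gives the other hypothesis of Proposition 4.1.

(2) Apply the same argument, with $n=2d$, to $X\times X$ and $X\times X'$. The diagonal has a cycle class in $H^{2d}(X\times X,\Omega^{\ge d})$. Multiplication by $\pi^{i-d}$ on $\Omega^i$ is a map of complexes $(\Omega^{\ge d},\mathrm d)\to(\Omega^{\ge d},\pi\,\mathrm d)$. Hence the Hodge class of the diagonal of $X_k$ lies in $V^{2d}_d$.

By Proposition 4.1, this class also lifts to $H^{2d}(F^d_\pi)$ on $X\times X'$. It therefore lifts to
$$H^d(X\times X',\Omega^d)=\bigoplus_i\operatorname{Hom}\big(R\Gamma(X,\Omega^i),R\Gamma(X',\Omega^i)\big),$$
where we have used the Künneth formula and Serre duality. The resulting maps of perfect complexes reduce modulo $\pi$ to the action of the diagonal, which is an isomorphism. By Nakayama's lemma they are isomorphisms. ∎

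## 5. Proof of Theorem C

In §§5–6 the field $k$ is finite, and we enlarge it when necessary.

### Two geometric constructions

**Quotients.** We use the construction of [Li1]. Let a finite cyclic group $G$ act on a projective abelian scheme $A/\mathcal O$. Let $\mathcal E$ be the canonical lift of an ordinary elliptic curve. After enlarging $k$, we can embed $G$ in $\mathcal E$ as a closed constant subgroup. The diagonal action on $A\times\mathcal E$ is free. So
$$Z(A)=(A\times\mathcal E)/G$$
is smooth and projective, and its formation commutes with base change. We have
$$H^0(Z(A)_K,\Omega^2)=H^0(A_K,\Omega^2)^G\oplus H^0(A_K,\Omega^1)^G. \tag{5.1}$$

**Cutting down to threefolds.** Let $Z/\mathcal O$ be smooth and projective with geometrically connected fibres of dimension $\ge4$, and let $\mathcal L$ be ample. For $\nu\gg0$, choose a section of $\mathcal L^\nu$ on $Z_k$ with smooth zero locus. It lifts to $Z$ by Serre vanishing. The zero locus of the lift is smooth, with geometrically connected fibres.

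By weak Lefschetz, the zero locus has the same degree-two Hodge numbers on the generic fibre. It also has the same $H^2_{\rm cris}$ on the special fibre, by the crystalline weak Lefschetz theorem for sections of large degree [Ber].

If $(Z,\mathcal L)\cong(Z',\mathcal L')$ modulo $q$, we can reduce the section modulo $q$ and lift it to $Z'$. The two zero loci are then isomorphic modulo $q$. Repeating this reduces the dimension to three.

### Congruent lattices

Put $q=p^N$. Let $\zeta$ be a primitive $p^{3N}$-th root of unity, and let $f(x)$ be its cyclotomic polynomial, of degree $e$. Put $\mathcal O=W[\zeta]$ and $\Lambda=\mathbb Z_p[x]/f$. A *lattice* is a $\Lambda\otimes\mathcal O$-module that is finite free over $\mathcal O$.

Set $\alpha=\zeta$ and $\beta=\zeta\zeta_p$. Then $\alpha^{\pm1},\beta^{\pm1}$ are four distinct roots of $f$.

**Lemma 5.1.** *There are lattices $L,L'$ with $L/q\cong L'/q$, on which $x$ has characteristic polynomials $f^{2q}/(x-\beta)^q$ and $f^{2q}/(x-\alpha)^q$ respectively.*

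*Proof.* For a polynomial $b$, write $[b]=(\mathcal O/q)[x]/(b)$. Let $\gamma$ be a root of $f$ and put $y=x-\gamma$. The polynomial $f$ is divisible by $(\gamma+y)^{p^{3N-1}}-\gamma^{p^{3N-1}}$. For $0<i<q$,
$$v_p\binom{p^{3N-1}}{i}=3N-1-v_p(i)\ge2N.$$
So for $1\le j\le q$ we can write $f=y^jb_j+q^2yc_j$ with $b_j,c_j\in\mathcal O[x]$. Consider the matrices
$$\begin{pmatrix}y^j&q\\-qyc_j&b_j\end{pmatrix},\qquad \begin{pmatrix}y^{j-1}&q\\-qc_j&b_j\end{pmatrix}$$
over $\mathcal O[x]$. Their determinants are $f$ and $f/y$. These are monic, so both matrices are injective modulo $\pi$. Their cokernels are therefore lattices, with characteristic polynomials $f$ and $f/y$. Modulo $q$, the cokernels are $[y^j]\oplus[b_j]$ and $[y^{j-1}]\oplus[b_j]$.

Sum over $j=1,\dots,q$. We obtain lattices $M_\gamma$ and $M'_\gamma$, with characteristic polynomials $f^q$ and $f^q/(x-\gamma)^q$, such that
$$M_\gamma/q\cong M'_\gamma/q\oplus[(x-\gamma)^q].$$

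For $1\le i\le q$, the element $\binom qi(\alpha-\beta)^i$ has valuation $N-v_p(i)+\frac i{p-1}\ge N$. Hence $(x-\alpha)^q\equiv(x-\beta)^q\pmod q$. Take $L=M_\alpha\oplus M'_\beta$ and $L'=M'_\alpha\oplus M_\beta$. ∎

### Congruent abelian schemes

Let $G=\langle g\rangle$ be cyclic of order $p^{3N}$.

**Lemma 5.2.** *There are an integer $h$ and polarized abelian schemes $A,A'$ over $\mathcal O$ with $G$-actions, having the following properties.*

1. *They are isomorphic modulo $q$, compatibly with the polarizations and the actions.*
2. *All eigenvalues of $g$ on $\operatorname{Lie}A_K$ are roots of $f$. The roots $\beta$ and $\beta^{-1}$ have multiplicities $h-q$ and $h+q$. Every other root has multiplicity $h$.*
3. *The same holds for $A'$, with $\alpha$ in place of $\beta$.*

*Proof.* *The special fibre.* Choose an imaginary quadratic field $F_0$ in which $p$ splits, and put $F=F_0(\zeta)$. There are two conjugate primes $v,\bar v$ of $F$ above $p$, and $\mathcal O_{F,v}=\Lambda$.

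For $0\le a\le e$, choose a CM type of $F$ containing exactly $a$ embeddings that induce $v$. An abelian variety of this type with multiplication by $\mathcal O_F$ has potentially good reduction. Call its reduction $A_a$. The group $A_a[v^\infty]$ has dimension $a$. Its Dieudonné module is free of rank one over the discrete valuation ring $\Lambda\otimes W$. So its Lie algebra is $k[x]/(x-1)^a$.

Write $L/\pi=\bigoplus_{i=1}^hk[x]/(x-1)^{a_i}$. Put $\bar A=\prod_i A_{a_i}$, with $g$ acting by $\zeta$, and put $\mathcal G_1=\bar A[v^\infty]$. Then $\operatorname{Lie}\mathcal G_1\cong L/\pi$.

Choose a polarization whose Rosati involution induces complex conjugation on $F$. It gives an isogeny $\bar A[\bar v^\infty]\to\mathcal G_1^\vee$. After dividing $\bar A$ by the kernel, we may assume that
$$\bar A[p^\infty]=\mathcal G_1\times\mathcal G_1^\vee,$$
that $g$ acts as $(g,(g^{-1})^\vee)$, and that some polarization induces a multiple of the tautological pairing.

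*Lifting.* Suppose that $\mathcal G_j$ is a lift of $\mathcal G_1$ to $\mathcal O/\pi^j$, with its $\Lambda$-action, and that $\operatorname{Lie}\mathcal G_j\cong L/\pi^j$. Evaluate its covariant Dieudonné crystal on the square-zero thickening $\mathcal O/\pi^{j+1}$, and call the value $\mathbb D$.

The module $\mathbb D$ is free over $\mathcal O/\pi^{j+1}$, and $\mathbb D\otimes k$ is free of rank $h$ over $\Lambda\otimes k$. So $\mathbb D$ is free of rank $h$ over $\Lambda\otimes\mathcal O/\pi^{j+1}$. The surjection $\mathbb D\to L/\pi^j$ therefore lifts to a $\Lambda$-linear surjection $\mathbb D\to L/\pi^{j+1}$. Its kernel is a $\Lambda$-stable lift of the Hodge filtration. By Grothendieck–Messing theory [Me], it defines a lift $\mathcal G_{j+1}$ with $\Lambda$-action and Lie algebra $L/\pi^{j+1}$.

Carry this out up to $\mathcal O/q$. Then continue in two ways, using $L$ and using $L'$. We obtain $\mathcal G$ and $\mathcal G'$ over $\mathcal O$, equal modulo $q$, with Lie algebras $L$ and $L'$.

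By the Serre–Tate theorem, $\mathcal G\times\mathcal G^\vee$ and $\mathcal G'\times\mathcal G'^\vee$ define formal lifts $A$ and $A'$ of $\bar A$. The action and the polarization lift to both. Hence they algebraize, and they satisfy (1).

*Multiplicities.* Let $l(\chi)$ be the multiplicity of a root $\chi$ of $f$ on $L$. The module $\operatorname{Lie}\mathcal G^\vee$ is dual to the kernel of $(\Lambda\otimes\mathcal O)^h\to L$. So $\chi$ has multiplicity $l(\chi)+h-l(\chi^{-1})$ on $\operatorname{Lie}A_K$. Lemma 5.1 now gives (2), and likewise (3). ∎

*Proof of Theorem C.* Put $Z=Z(A\times A)$ and $Z'=Z(A\times A')$. They are isomorphic modulo $q$. They carry ample line bundles that agree modulo $q$: pull back the Poincaré bundles by the graphs of the polarizations, tensor with an ample bundle on $\mathcal E$, and take norms.

Neither $A\times A$ nor $A\times A'$ has invariant $1$-forms on the generic fibre. If $r(\chi)$ is the multiplicity of $\chi$ on the Lie algebra, the invariant $2$-forms have dimension
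$$\sum_{\{\chi,\chi^{-1}\}}r(\chi)r(\chi^{-1}),$$
where the sum has $e/2$ terms. By (5.1) and Lemma 5.2,
$$h^{2,0}(Z_K)=2eh^2-4q^2,\qquad h^{2,0}(Z'_K)=2eh^2-2q^2 .$$
Cutting down to threefolds gives $X$ and $X'$. The last assertion of the theorem follows from Proposition 4.1 with $c=1$ and $n=2$. ∎

## 6. Proof of Theorem D

The construction uses the failure of exactness for abelian schemes over ramified bases, which goes back to Raynaud and Serre; see [BLR, §7.5].

Put $F=\mathbb Q(\zeta_{p+1})$ and $\Gamma=\mu_{p+1}\subset\mathcal O_F^\times$. The prime $p$ is unramified in the CM field $F$, and its Frobenius is complex conjugation. So every prime $v\mid p$ is stable under conjugation and has residue field $\mathbb F_{p^2}$.

Choose a sufficiently large finite extension $K/\mathbb Q_p$ and an abelian scheme $J_1/\mathcal O$ with complex multiplication by $\mathcal O_F$, of type $\Phi$. We assume that its $p$-torsion points are $K$-rational. Let $J_2$ be the same abelian scheme with the conjugate action. It has type $\bar\Phi$.

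**Lemma 6.1.** *There is an $\mathcal O_F$-stable finite flat subgroup $H\subset J_1[p]\times J_2[p]$ whose special fibre is the kernel of Frobenius on $(J_1\times J_2)_k$.*

*Proof.* Fix $v\mid p$. The group $J_1[v^\infty]$ has dimension one and height two, and $W(\mathbb F_{p^2})$ acts on it. So it is a one-dimensional formal group.

By averaging, choose a coordinate $x$ on which the Teichmüller group $\mathbb F_{p^2}^\times$ acts through a character $\chi$. Let $y$ be the same coordinate viewed on $J_2$. The group acts on $y$ through $\chi^p$.

Let $b$ be a nonzero point of $J_1[v]$, and put $\varpi=x(b)\in\pi\mathcal O$. Let $H_v$ be the flat closure of $\mathbb F_{p^2}\cdot(b,b)$. Its nonzero points have coordinates $(\chi(a)\varpi,\chi(a)^p\varpi)$, with $a\in\mathbb F_{p^2}^\times$. Hence on $H_v$
$$x^p=\varpi^{p-1}y,\qquad y^p=\varpi^{p-1}x.$$
The special fibre of $H_v$ is therefore contained in $\{x^p=y^p=0\}$. Both have order $p^2$, so they are equal. Take $H=\prod_vH_v$. ∎

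Let $I$ be the kernel of the sum map $J_2^p\to J_2$. The cyclic group $C_p$ acts on $I$ by permuting the factors. The diagonal embeds $J_2[p]$ in $I$ as a subgroup on which $C_p$ acts trivially. So we may regard $H$ as a subgroup of $J_1\times I$, and put
$$A=J_1\times\big((J_1\times I)/H\big).$$
The cyclic group $G=C_p\times\Gamma$ acts on $A$, with $C_p$ acting trivially on both copies of $J_1$. Let $Z=Z(A)$.

**The generic fibre.** The characters of $G$ on $\operatorname{Lie}A_{\bar K}$ are of two kinds:

* $(1,\phi)$, with $\phi\in\Phi$;
* $(\psi,\phi^{-1})$, with $\psi\ne1$ and $\phi\in\Phi$.

None is trivial. A product of two characters of the same kind is nontrivial on $\Gamma$, because $\Phi\cap\bar\Phi=\emptyset$. A product of two characters of different kinds is nontrivial on $C_p$. By (5.1) and Hodge symmetry,
$$h^{2,0}(Z_K)=h^{0,2}(Z_K)=0.$$

**The special fibre.** By Lemma 6.1, $H_k$ is the product of the Frobenius kernels of $J_{1,k}$ and $J_{2,k}$. So there is a $G$-equivariant decomposition
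$$A_k=T\times I',\qquad T=J_{1,k}\times J_{1,k}^{(p)},$$
and $C_p$ acts trivially on $T$.

The characters of $\Gamma$ on the first coherent cohomology group of $J_{1,k}^{(p)}$ are the $p$-th powers of those for $J_{1,k}$. Since $\Gamma$ has order $p+1$, they are their inverses. Hence $H^2(T,\mathcal O_T)^\Gamma\ne0$.

The map $H^2_{\rm cris}(T/W)\to H^2(T,\mathcal O_T)$ is surjective, and $|\Gamma|$ is prime to $p$. So there is a class $\xi\in H^2_{\rm cris}(T/W)^\Gamma$ with nonzero image. For an abelian variety, Mazur's theorem [BO, Theorem 8.26] says that a class whose Frobenius is divisible by $p$ reduces into the first step of the Hodge filtration. Therefore
$$\varphi(\xi)\notin pH^2_{\rm cris}(T/W).$$

The pullback of $\xi$ to $T\times(\mathcal E_k/C_p)$ is $\Gamma$-invariant. Since $\Gamma$ acts freely there and has order prime to $p$, this class descends to $\big(T\times(\mathcal E_k/C_p)\big)/\Gamma$. Pull it back along the projection from $Z_k$. We obtain a class $\eta\in H^2_{\rm cris}(Z_k/W)$ whose restriction along $T\to A_k\times\{0\}\to Z_k$ is $\xi$.

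The group $H^2_{\rm cris}(T/W)$ is torsion-free. It follows that $\varphi(\eta)$ is not divisible by $p$ in $H^2_{\rm cris}(Z_k/W)/\text{torsion}$. Cutting $Z$ down to a threefold as in §5 proves Theorem D. ∎
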